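\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\jw}{\langle w\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Regular and spiral interfaces]{Regular and spiral interfaces in two-phase singularly perturbed fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the interfaces produced by sign-changing solutions of
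$$F(D^2u_\eps)=\frac1\eps\beta\Big(\frac{u_\eps}{\eps}\Big),$$
where $F$ is uniformly elliptic and $\beta\in C_c(-1,1)$ is nonnegative. Suppose that $F$ has a recession operator $F^*$ and that $p\mapsto F^*(p\otimes p)^{1/2}$ is convex. This holds for every convex $F$, and for every rotation invariant $F$ that has a recession operator. We prove, in all dimensions, that near each nondegenerate two-phase point the level sets of $u_\eps$ are $C^{1,\alpha}$ uniformly in $\eps$. They converge to a $C^{1,\alpha}$ free boundary on which an explicit transmission law holds classically. No flatness, minimality, or stability is assumed. We then show that this fails for general operators. For a uniformly elliptic $F$ in $\R^6$, all solutions of a fixed Dirichlet problem converge to a logarithmic spiral with two nondegenerate phases and no homogeneous blow-up at its center. The regularity theorem rests on a two-point maximum principle and an improvement of flatness that is uniform in $\eps$.
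\end{abstract}

\maketitle

\section{Introduction}

\subsection{From uniform bounds to the limiting interface}

A singular perturbation is analyzed in two stages. Uniform estimates first produce a limit. One then has to describe the interface onto which the reaction collapses. For the flame propagation model driven by the Laplacian, the first stage goes back to Berestycki, Caffarelli, and Nirenberg \cite{BCN}. In the two-phase setting, the second was developed by Caffarelli, Lederman, and Wolanski \cite{CLW,LW}. There the monotonicity formula of \cite{ACF} makes nondegenerate two-phase blow-ups planar, and Caffarelli's theory \cite{C} then applies.

For fully nonlinear operators, Ricarte and Teixeira \cite{RT} treated nonnegative solutions. The uniform Lipschitz bound for sign-changing solutions is a recent theorem of Nascimento, Sobral, and Teixeira \cite{NST}. They leave the second stage open. They ask for the transmission law, the classification of blow-ups, and the regularity of the limiting interface, and in particular for the global profiles that the approximation selects when $F$ is a general uniformly elliptic operator.

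The closest sharp-interface result is due to De Silva and Savin \cite{DS}. If $F$ is homogeneous and either concave or convex, and the law $u_\nu^+=G(u^-_\nu)$ does not depend on the normal, then global Lipschitz solutions with a negative phase are two-plane solutions; see \cite{CDS} for $n=2$. This does not settle the question even for convex $F$, because the law generated by the reaction depends on the normal, in general only in a Lipschitz way. It also gives no information for $\eps>0$. Uniform regularity of diffuse layers has been studied mainly for variational problems \cite{CCo,S,AS}.

\subsection{Main results and their scope}

We consider viscosity solutions of
\begin{equation}\label{eq}
F(D^2u)=\beta_\eps(u),\qquad \beta_\eps(s):=\eps^{-1}\beta(s/\eps),
\end{equation}
in domains of $\R^n$, $n\ge2$. Here $F$ is $(\lambda,\Lambda)$-elliptic, $F(0)=0$, and $0\le\beta\in C_c(-1,1)$. We normalize $2\int\beta=1$; any other positive strength reduces to this one on dividing $u$ by a constant. The regularity results use the hypothesis
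\begin{equation}\tag{H}\label{H}
F^*(M):=\lim_{t\to\infty}\frac{F(tM)}t\ \text{ exists for all }M,
\quad\text{and}\quad H(p):=\sqrt{F^*(p\otimes p)}\ \text{ is convex}.
\end{equation}
Every convex $F$ satisfies \eqref{H}, since $F(tM)/t$ is then monotone in $t$ and $H$ is a supremum of Hilbert norms. So does every rotation invariant $F$ for which $F^*$ exists, since $H$ is then a multiple of $|p|$. The latter class includes both Pucci operators, and operators that are neither convex nor concave.

Our first theorem says that one sufficiently negative value makes the whole layer regular in a ball of fixed size.

\begin{theorem}[Uniform regularity of the layer]\label{thm:layer}
Assume \eqref{H}. There is $\alpha=\alpha(n,\lambda,\Lambda)\in(0,1)$, and for all $L,m>0$ there are $r_0\in(0,1/2)$ and $C$, depending only on $F,\beta,L,m$, with the following property. Let $u_\eps$ be an $L$-Lipschitz solution of \eqref{eq} in $B_1$ with $|u_\eps(0)|\le\eps$. Suppose that
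$$u_\eps(y)\le-m|y|\qquad\text{for some $y$ with }C\eps\le|y|\le r_0 .$$
Then $|\nabla u_\eps|\ge1/C$ in $B_{r_0}$, and
$$\left[\frac{\nabla u_\eps}{|\nabla u_\eps|}\right]_{C^{0,\alpha}(B_{r_0})}\le C .$$
\end{theorem}

By \cite{NST}, an $L^\infty$ bound on a larger ball supplies the constant $L$.

\begin{theorem}[The limiting interface]\label{thm:limit}
Assume \eqref{H}, and let $u$ be a locally uniform limit in $B_1$ of solutions of \eqref{eq} with $\eps\to0$. Then $\nabla u$ extends continuously from $\{u<0\}$ to the closure of this set in $B_1$. Let $x_0\in B_1\cap\partial\{u<0\}$ be nondegenerate, that is,
\begin{equation}\label{nondeg}
\limsup_{x\to x_0}\frac{u^-(x)}{|x-x_0|}>0 .
\end{equation}
Then near $x_0$ the set $\{u=0\}$ is a $C^{1,\alpha}$ hypersurface separating the two phases, $u$ is $C^{1,\alpha}$ up to it from each side, and on it
\begin{equation}\label{law}
F^*(\nabla u^+\otimes\nabla u^+)-F^*(\nabla u^-\otimes\nabla u^-)=1 .
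\end{equation}
\end{theorem}

We also obtain a symmetry theorem of De Giorgi type in every dimension.

\begin{theorem}[Entire solutions]\label{thm:entire}
Let $F$ be positively homogeneous of degree one and satisfy \eqref{H}. If $F(D^2u)=\beta(u)$ in $\R^n$ and $|u|\le C(1+|x|)$, then either $u^-=o(|x|)$ at infinity or $u$ is one-dimensional.
\end{theorem}

For general operators, the approximation can select singular two-phase profiles. This happens even when the transmission law is the classical one, $|\nabla u^+|^2-|\nabla u^-|^2=1$.

\begin{theorem}[Selection of a spiral]\label{thm:spiral}
Identify $\R^6$ with $\mathbb C^3$. There exist a uniformly elliptic $F$, with $F(M)=\tr M$ for $M\ge0$, constants $\kappa,\tau>0$, and a Lipschitz function $u:\R^6\to\R$ such that:
\begin{enumerate}
\item[(a)] $u(rz)=r\,u(e^{i\tau\log r}z)$ for all $r>0$, and $u(z)$ has the sign of $Q(e^{i\tau\log|z|}z)$, where $Q(x+iy)=|x|^2-\kappa|y|^2$;
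\item[(b)] for every $\beta$ as above, every family of solutions $u_\eps\in C(\overline B_1)$ of \eqref{eq} with $u_\eps=u$ on $\partial B_1$ converges uniformly to $u$ as $\eps\to0$. Such solutions exist for every $\eps$.
\end{enumerate}
\end{theorem}

Thus $\sup_{B_r}u^\pm=c_\pm r$ with $c_\pm>0$, while the blow-ups at the origin form a circle of rotated spirals. Adding variables, and adding their Laplacian to $F$, gives singular limits for all $n\ge6$. In this example $F(tp\otimes p)=t|p|^2$ for $t\ge0$, so only the first half of \eqref{H} fails.

Two questions remain open here. We do not know whether the convexity of $H$, which fails for some concave operators, can be removed. We also make no claim about the geometry of the interface where \eqref{nondeg} fails. Such points belong to the one-phase theory, in which singularities occur already for the Laplacian \cite{DJ}.

\subsection{Structure of the argument}

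We compose $u_\eps$ with the inverse of an exact planar profile. Against test functions whose gradient is close to that of the profile, the new function satisfies homogeneous Pucci inequalities, whatever the thickness. This gives an improvement of flatness down to the scale $\eps$, for every $F$.

Flatness itself comes from a two-point argument. Under \eqref{H}, dividing the two phases of a planar solution by $\sqrt{1+t^2}$ and $t$, for the right $t$, gives a linear function with $H(\nabla\,\cdot)=1$. For a global limit we take the least $t$ for which the function so obtained is $1$-Lipschitz in the norm dual to $H$. A strict inequality for pairs of points at one large distance propagates to all smaller distances and lowers $t$. Hence every blow-down has an extremal pair, and this forces it to be planar.

For the counterexample, we start from a quadratic cone whose two sides solve different equations. We rotate it slowly in $\log|z|$ and make the negative phase small. Hessians of equal size in the two phases then occur a quarter turn apart, and one elliptic operator can vanish on both. Explicit barriers make the spiral the only possible limit.

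\subsection{Sources of the methods and machine assistance}

The planar profiles, and the device of varying their strength, are those of \cite[Section~4]{NST}. The linearization follows De Silva \cite{D} and De Silva, Ferrari, and Salsa \cite{DFS}. Two-point arguments go back at least to Ishii and Lions \cite{IL}, and are combined with one-dimensional profiles in \cite{AX}. The use of the maximal slope, and the first half of Lemma~\ref{lem:rigid}, are modeled on \cite{DS}. Building an operator from prescribed Hessians is the method of Nadirashvili and Vl\u adu\c t \cite{NV}. Complementary cones for two different operators appear in \cite{CDS,ST}, a spiral interface of another kind in \cite{AK}, and barriers for symmetric cones in \cite{DJ,FTW}. This paper was written by an AI model, and its proofs have not been formalized.

\subsection{Plan of the paper}

Section~\ref{sec:pre} contains the basic tools. Section~\ref{sec:flat} treats flat layers, and Section~\ref{sec:global} classifies global limits. Theorems \ref{thm:layer}--\ref{thm:entire} are proved in Section~\ref{sec:completion}, and Theorem~\ref{thm:spiral} in Section~\ref{sec:spiral}.

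\section{Preliminaries}\label{sec:pre}

\subsection{Notation and known estimates}

Ellipticity means $\PP^-(M-M')\le F(M)-F(M')\le\PP^+(M-M')$, where $\PP^\pm=\PP^\pm_{\lambda,\Lambda}$ are the Pucci operators. The \emph{Pucci class} consists of the continuous $v$ with $\PP^-(D^2v)\le0\le\PP^+(D^2v)$. We write $s^\pm=\max(\pm s,0)$, $x=(x',x_n)$, and $\KK_m=\{p:m\le|p|\le1/m\}$. Exponents denoted by $\alpha$ depend only on $n,\lambda,\Lambda$ and may decrease from one statement to the next.

From \cite{CC} we use the Harnack inequality, the strong maximum principle, and the interior $C^{1,\bar\alpha}$ estimate for $F(D^2v)=f\in L^\infty$. We also use that a subsolution minus a supersolution of $F=0$ is a subsolution of $\PP^+=0$ \cite[Theorem~5.3]{CC}, and Hopf's lemma. Two further results are quoted.

\emph{Boundary estimate} \cite{LZ}. Let $v$ be in the Pucci class in a half-ball centered at $0$, continuous up to the boundary. Suppose its trace on the flat side is within $C_1|x'|^{1+\alpha}$ of an affine function with coefficients at most $C_1$, where $\alpha$ is small. Then $v$ is within $C_2|x|^{1+\alpha}$ of an affine function with coefficients at most $C_2=C(C_1+\|v\|_\infty)$.

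\emph{Lipschitz estimate} \cite[Theorem~1.1]{NST}. Solutions of \eqref{eq} in $B_1$ satisfy $\|\nabla u\|_{L^\infty(B_{1/2})}\le C(n,\lambda,\Lambda,\beta)(1+\|u\|_{L^\infty(B_1)})$. We use this only to obtain a Lipschitz constant in Theorems \ref{thm:limit} and~\ref{thm:entire}.

The Ishii--Lions argument will be used in the following form.

\begin{lemma}[Coupling]\label{lem:coupling}
Let $v,w$ solve $F=0$ near $x_0,y_0$ respectively. Let $P\in C^2$, $|e|=1$, and $a>0$. Suppose that on $\Sigma=\{x-y\in x_0-y_0+\R e\}$ the function $v(x)-w(y)+P(x,y)$ exceeds its value at $(x_0,y_0)$ by at most $o(|x-x_0|^2+|y-y_0|^2)$. If $\partial^2_{(\xi,\xi)}P(x_0,y_0)\ge-a$ for all unit $\xi$, then $\partial^2_{(e,-e)}P(x_0,y_0)\le6n\Lambda a/\lambda$.
\end{lemma}

\begin{proof}
Subtracting $a(|x-x_0|^2+|y-y_0|^2)$ produces a strict local maximum on $\Sigma$. Subtracting also $j\dist((x,y),\Sigma)^2$ produces unconstrained local maxima that tend to $(x_0,y_0)$ as $j\to\infty$. The penalty is constant along $(\xi,\xi)$ and $(e,-e)$. For large $j$, the theorem of sums \cite[Theorem~3.2]{CIL} therefore gives matrices $X,Y$ with $F(X)\ge0\ge F(Y)$ such that $M:=X-Y-6aI$ satisfies $M\le0$ and $Me\cdot e\le-\partial^2_{(e,-e)}P(x_0,y_0)$. The claim follows from $0\le\PP^+(X-Y)\le\lambda Me\cdot e+6n\Lambda a$.
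\end{proof}

\subsection{Straightening the layer}

For $p\ne0$ and $y\ge0$, define $k(p,y)\ge0$ by $F(k\,p\otimes p)=y$. For $|\tau|\le1/2$, put
$$\sigma_{p,\tau}(s)^2=1+2\int_{-\infty}^sk\big(p,(1+\tau)\beta_\eps(t)\big)\,dt,\qquad
T_{p,\tau}(s)=\int_0^s\frac{dt}{\sigma_{p,\tau}(t)},\qquad S(p,\tau)=\sigma_{p,\tau}(\infty).$$
We omit $\tau$ when it is zero. The inverse $\phi=T_{p,\tau}^{-1}$ is $C^2$ and satisfies $F(\phi''p\otimes p)=(1+\tau)\beta_\eps(\phi)$. Thus $T_p^{-1}(p\cdot x+c)$ solves \eqref{eq}. The associated two-plane function is
$$V_p(x)=S(p)(p\cdot x)^+-(p\cdot x)^- .$$
Ellipticity gives $y/\Lambda\le|p|^2k(p,y)\le y/\lambda$, and $|k(p,y)-k(p',y')|\le C(y|p-p'|+|y-y'|)$ on $\KK_m$. Hence, on $\KK_m$,
\begin{equation}\label{sigma}
1\le\sigma_{p,\tau}\le C,\qquad\|\sigma_{p,\tau}-\sigma_{p',\tau'}\|_\infty\le C(|p-p'|+|\tau-\tau'|).
\end{equation}
Since $\sigma_{p,\tau}$ is constant on each side of $[-\eps,\eps]$,
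\begin{equation}\label{T}
T_{p,\tau}(s)=\frac{s^+}{S(p,\tau)}-s^-+O(\eps),
\end{equation}
and the error is $C\eps$-Lipschitz in $(p,\tau)$. Moreover,
\begin{equation}\label{J}
S(p)^2=1+|p|^{-2}J(p/|p|),
\end{equation}
where $1/\Lambda\le J\le1/\lambda$ and the Lipschitz constant of $J$ is at most $C(n,\lambda,\Lambda)$.

The rescaling $u_r(x):=u(rx)/r$ solves \eqref{eq} with operator $rF(\cdot/r)$ and thickness $\eps/r$. It replaces $T(s)$ by $T(rs)/r$ and leaves $S$ unchanged. If $F^*$ exists, then $\eps k(p,y/\eps)\to y/H(p)^2$ as $\eps\to0$, so
\begin{equation}\label{Slim}
S(p,\tau)^2\longrightarrow1+(1+\tau)H(p)^{-2}.
\end{equation}

\begin{lemma}[Straightening]\label{lem:straight}
There is $c_0=c_0(n,\lambda,\Lambda)>0$ with the following property. Let $u$ solve \eqref{eq}, let $0<\tau\le1/2$, and let $d\in C^2$ satisfy $|\nabla d(x)-p|\le c_0\tau|p|$. If $d$ touches $T_{p,\tau}(u)$ from below at $x$, then $\PP^-(D^2d(x))\le0$. If $d$ touches $T_{p,-\tau}(u)$ from above at $x$, then $\PP^+(D^2d(x))\ge0$.
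\end{lemma}

\begin{proof}
In the first case let $\phi=T_{p,\tau}^{-1}$, so that $\phi(d)$ touches $u$ from below. At $x$ we have $0\le\phi''|p|^2\le2\beta_\eps(u)/\lambda$. Hence
$$F(\phi''\nabla d\otimes\nabla d)\ge(1+\tau-Cc_0\tau)\beta_\eps(u)\ge\beta_\eps(u).$$
It follows that $\beta_\eps(u)\ge F(D^2\phi(d))\ge\beta_\eps(u)+\phi'\PP^-(D^2d)$. The second case is symmetric.
\end{proof}

The next lemma is a version of \cite[Lemma~4.3]{NST} for half-relaxed limits.

\begin{lemma}[Limit conditions]\label{lem:limit}
Let $u_j$ be locally uniformly bounded solutions of \eqref{eq} with operators $F_j\to F_\infty$, thicknesses $\eps_j\to0$, and $S_j\to S$. Let $u^*$ and $u_*$ be their upper and lower half-relaxed limits.
\begin{enumerate}
\item[(a)] At points where they do not vanish, $u^*$ is a subsolution and $u_*$ is a supersolution of $F_\infty=0$.
\item[(b)] Let $d\in C^2$, $d(x_0)=0$, $p=\nabla d(x_0)\ne0$, and $\sigma>0$. If $\sigma d^+-d^-$ touches $u_*$ from below at $x_0$, then $\sigma\le S(p)$. If it touches $u^*$ from above at $x_0$, then $\sigma\ge S(p)$.
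\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the usual stability, since the reaction vanishes at the approximate contact points. For (b), suppose that $\sigma>S(p)$ at a lower contact. Choose $\delta,\tau>0$ with $(1+2\delta)S(\tilde p,\tau)<\sigma$, where $\tilde p=(1+\delta)p$. Then
$$\tilde d=(1+\delta)d+Kd^2-|x-x_0|^2$$
touches $(u_*)^+/S(\tilde p,\tau)-(u_*)^-$ strictly from below, and $\PP^-(D^2\tilde d(x_0))>0$ for large $K$. By \eqref{T}, vertical translates of $\tilde d$ touch $T_{\tilde p,\tau}(u_j)$ from below at points tending to $x_0$. This contradicts Lemma~\ref{lem:straight}. For upper contacts, use $(1-\delta)d-Kd^2+|x-x_0|^2$ and $-\tau$.
\end{proof}

\section{Regularity of flat diffuse layers}\label{sec:flat}

In this section $F$ is any $(\lambda,\Lambda)$-elliptic operator with $F(0)=0$.

\begin{theorem}[Flat layers]\label{thm:flat}
For $m\in(0,1)$ there are $\eta_0>0$ and $C$, depending only on $n,\lambda,\Lambda,\beta,m$, with the following property. Let $u$ solve \eqref{eq} in $B_1$, and suppose that
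$$\|u-V_p\|_{L^\infty(B_1)}\le\eta,\qquad p\in\KK_m,\qquad\eps\le\eta\le\eta_0 .$$
\begin{enumerate}
\item[(a)] For each $x_0\in B_{3/4}$ with $|u(x_0)|\le\eps$ there is $p(x_0)$ such that $|p(x_0)-p|\le C\eta$ and
$$|u(x)-V_{p(x_0)}(x-x_0)|\le C\big(\eta|x-x_0|^{1+\alpha}+\eps\big)\qquad\text{in }B_{1/4}(x_0).$$
\item[(b)] In $B_{1/2}$ we have $\nabla u\cdot p/|p|\ge m/2$ and $[\nabla u/|\nabla u|]_{C^{0,\alpha}}\le C$.
\end{enumerate}
\end{theorem}

\subsection{The linearized transmission problem}

Let $F^\pm$ be $(\lambda,\Lambda)$-elliptic with $F^\pm(0)=0$. Let $\theta\in[0,1]$, and let $h$ be $L_0$-Lipschitz with $h(0)=0$, where $L_0=L_0(n,\lambda,\Lambda)$. Consider
\begin{equation}\label{trans}
F^\pm(D^2w)=0\ \text{ in }B_1\cap\{\pm x_n>0\},\qquad
\partial_n^+w-\theta\,\partial_n^-w=h(\nabla'w)\ \text{ on }\{x_n=0\},
\end{equation}
where $\partial_n^\pm$ are the one-sided derivatives. Put $\Theta(q)=h(q')-(1-\theta)q_n$. The condition on the hyperplane is tested with functions $f+Ax_n^+$, $f\in C^2$. It requires $A\le\Theta(\nabla f)$ at lower contacts and $A\ge\Theta(\nabla f)$ at upper contacts.

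A lower test that violates this condition still does so after adding $-\delta|x_n|+Kx_n^2-|x-x_0|^2$, with $\delta$ small. We may therefore assume that a violating lower test touches strictly and has $\PP^-(D^2f)>0$. The symmetric statement holds for upper tests. In particular, the condition passes to uniform limits, even when the operators $F^\pm$ vary.

For $h=0$ the following estimate is in \cite{DFS}; see \cite{E} for general oblique conditions. We include a proof because we need semicontinuous functions.

\begin{lemma}\label{lem:trans}
Let $-1\le w_*\le w^*\le1$ be a lower semicontinuous supersolution and an upper semicontinuous subsolution of \eqref{trans} that agree off $\{x_n=0\}$. Then $w_*=w^*=:w$. Moreover, for some $q$ with $|q|\le C_0=C_0(n,\lambda,\Lambda)$,
$$|w(x)-w(0)-q\cdot x-\Theta(q)x_n^+|\le C_0|x|^{1+\alpha}.$$
\end{lemma}

\begin{proof}
\emph{Step 1: H\"older continuity.} This step uses only the Pucci inequalities off the hyperplane and, on it, the viscosity inequalities
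\begin{equation}\label{class}
|\partial_n^+w-\theta\,\partial_n^-w|\le L_0|\nabla'w| .
\end{equation}
These are invariant under dilations and under affine changes of the values. So assume $0\le w_*\le w^*\le1$ and $w_*(e_n/2)\ge1/2$. Fix $\delta<1/4$ with $16L_0\delta<1$. On the cylinder $\{|x'|\le1/2,\ |x_n|\le\delta\}$ let
$$\rho=2x_n^+-x_n^-+\delta(1-16|x'|^2).$$
Then $\rho\le0$ on the bottom and on the side, while $w_*\ge c$ on the top by the Harnack inequality. For large $K$, the function $e^{K\rho}-1$ is a strict subsolution of $\PP^-=0$ off the hyperplane. On the hyperplane, $\partial_n^+\rho-\theta\partial_n^-\rho\ge1>L_0|\nabla'\rho|$. Thus $w_*-c'(e^{K\rho}-1)$ has no negative minimum if $c'$ is small, and $w_*\ge c''>0$ near $0$. Iterating, $\sup w^*-\inf w_*$ decays geometrically on balls centered on the hyperplane. Hence $w_*=w^*$, and interior estimates give a local $C^{0,\alpha}$ bound.

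\emph{Step 2: differences.} We claim that the difference of two continuous solutions $w_1,w_2$ satisfies \eqref{class}. Otherwise, by symmetry, a test $\varphi$ touches $w_1-w_2$ strictly from above on the hyperplane, with
\begin{equation}\label{bad}
\partial_n^+\varphi-\theta\partial_n^-\varphi<-L_0|\nabla'\varphi|
\end{equation}
near the contact and $\PP^+(D^2\varphi)<0$ off the hyperplane. Let $v_1$ be the sup-convolution of $w_1$ and $v_2$ the inf-convolution of $w_2$, both in $x'$ only. They are a subsolution and a supersolution of \eqref{trans}. The function $v_1-v_2-\varphi$ has a local maximum at a nearby point $\bar x$, which must lie on the hyperplane. The trace of $v_1$ is semiconvex and that of $v_2$ is semiconcave, so both are pointwise $C^{1,1}$ at $\bar x$.

In two small half-balls at $\bar x$, replace $v_i$ by the solution $\tilde v_i$ of $F^\pm=0$ with the same boundary values. Then $\tilde v_1\ge v_1$ is still a subsolution and $\tilde v_2\le v_2$ is still a supersolution. By the maximum principle, $\tilde v_1-\tilde v_2-\varphi$ is still maximal at $\bar x$. The boundary estimate gives
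$$\tilde v_i=\tilde v_i(\bar x)+q_i\cdot(x-\bar x)+A_ix_n^++O(|x-\bar x|^{1+\alpha}).$$
Blowing up at $\bar x$, we get $A_1\ge\Theta(q_1)$ and $A_2\le\Theta(q_2)$. Thus $v=\tilde v_1-\tilde v_2$ satisfies $\partial_n^+v-\theta\partial_n^-v\ge-L_0|\nabla'v|$ at $\bar x$. At that point $\nabla'v=\nabla'\varphi$, $\partial_n^+v\le\partial_n^+\varphi$, and $\partial_n^-v\ge\partial_n^-\varphi$. This contradicts \eqref{bad}.

\emph{Step 3: conclusion.} By Step 2, the estimate of Step 1 applies to tangential increments of $w$. The iteration in \cite[Lemma~5.6 and Corollary~5.7]{CC} bounds the trace of $w$ in $C^{1,\alpha}$. The boundary estimate then gives the expansion at $0$, with some coefficient $A$ in front of $x_n^+$. Blowing up shows that $A=\Theta(q)$.
\end{proof}

\subsection{Improvement of flatness}

We measure flatness by the scale-invariant quantity
$$E(x_0,r,p):=\frac1r\osc_{B_r(x_0)}\big(T_p(u)-p\cdot x\big),$$
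which vanishes on the exact planar solutions.

\begin{lemma}\label{lem:improve}
There are $\varrho=\varrho(n,\lambda,\Lambda)\in(0,1/4)$ and $\eta_1=\eta_1(n,\lambda,\Lambda,\beta,m)>0$ with the following property. Suppose that $u$ solves \eqref{eq} in $B_r(x_0)$, that $|u(x_0)|\le\eps\le\eta_1r$, that $p\in\KK_m$, and that $E(x_0,r,p)\le\eta\le\eta_1$. Then $E(x_0,\varrho r,p')\le\eta/2$ for some $p'$ with $|p'-p|\le C_0\eta$.
\end{lemma}

\begin{proof}
Fix $\varrho$ with $C_0\varrho^\alpha\le1/8$, and take $x_0=0$ and $r=1$. Suppose the claim fails along a sequence $F_j,u_j,p_j$ with $\eps_j,\eta_j\to0$. After rotations and passage to a subsequence, $p_j=b_je_n$, $b_j\to b$, and $S_j(p_j)\to S_0$. Then $u_j\to b(S_0x_n^+-x_n^-)$ uniformly. Set
$$w_j=\frac{T_{p_j}(u_j)-T_{p_j}(u_j(0))-p_j\cdot x}{\eta_j},\qquad
\Theta_j(q)=\frac{b_j}{\eta_j}\Big(1-\frac{S_j(p_j)}{S_j(p_j+\eta_jq)}\Big).$$
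By \eqref{J}, along a subsequence $\Theta_j(q)\to\Theta(q)=h(q')-(1-\theta)q_n$ locally uniformly. Here $\theta=S_0^{-2}$, $h(0)=0$, and the Lipschitz constant of $h$ is at most $\Lambda\sup_j\operatorname{Lip}J_j$.

We have $|w_j|\le1$. On compact subsets of $\{x_n\neq0\}$, the $w_j$ eventually solve homogeneous $(\lambda,\Lambda)$-elliptic equations. We may thus assume that they converge there to solutions of equations $F^\pm=0$. Let $w_*$ and $w^*$ be their half-relaxed limits. For fixed $q$ and $\tau$, \eqref{sigma} and \eqref{T} give
\begin{equation}\label{change}
\frac{T_{p_j+\eta_jq,\,\eta_j\tau}(u_j)-T_{p_j}(u_j(0))-p_j\cdot x}{\eta_j}
=w_j-\big(\Theta(q)+O(\tau)\big)x_n^++o(1).
\end{equation}

Suppose that $f+Ax_n^+$ touches $w_*$ from below at a point $\bar x$ of the hyperplane, with $q=\nabla f(\bar x)$ and $A>\Theta(q)$. We may assume that the contact is strict and $\PP^-(D^2f)>0$. For small $\tau>0$, the function $f$ touches the lower half-relaxed limit of \eqref{change} strictly from below. Hence vertical translates of $d_j=p_j\cdot x+\eta_jf$ touch $T_{p_j+\eta_jq,\eta_j\tau}(u_j)$ from below at points $x_j\to\bar x$. Since $\nabla d_j(x_j)=p_j+\eta_jq+o(\eta_j)$, this contradicts Lemma~\ref{lem:straight}. Upper contacts are symmetric.

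Lemma~\ref{lem:trans} now applies, and $w_j\to w$ locally uniformly. Take its vector $q$ and put $p_j'=p_j+\eta_jq$. Then \eqref{change}, with $\tau=0$, gives $E(0,\varrho,p_j')\le(2C_0\varrho^\alpha+o(1))\eta_j<\eta_j/2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $x_0$ be as in (a). By \eqref{T}, $E(x_0,1/4,p)\le C\eta$. Iterate Lemma~\ref{lem:improve}, with $m/2$ in place of $m$, at the radii $r_k=\varrho^k/4$ for as long as $\eps\le\eta_1r_k$. This gives vectors $p_k$ with $E(x_0,r_k,p_k)+|p_{k+1}-p_k|\le C2^{-k}\eta$. Let $p(x_0)$ be the last one. By \eqref{sigma}, replacing $p_k$ by $p(x_0)$ changes $E(x_0,r_k,\cdot)$ by at most $C2^{-k}\eta$. Hence, with $\varrho^{\alpha_1}=1/2$,
\begin{equation}\label{decay}
E(x_0,r,p(x_0))\le C\eta r^{\alpha_1}\qquad\text{for }\eps\le r\le1/4 .
\end{equation}
Together with \eqref{T}, this proves (a).

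Write $e(x_0)=p(x_0)/|p(x_0)|$. Let $x_1$ be another such point, with $r=\max(|x_0-x_1|,\eps)\le1/8$. On the disc $B_r(x_0)\cap(x_0+e(x_0)^\perp)$, the function $u$ oscillates by at most $C\eta r^{1+\alpha_1}$. By \eqref{decay} at $x_1$, so does $p(x_1)\cdot x$. Therefore
\begin{equation}\label{normals}
|e(x_0)-e(x_1)|\le C\eta\max(|x_0-x_1|,\eps)^{\alpha_1}.
\end{equation}

For $x\in B_{1/2}$, let $d=\dist(x,\{|u|\le\eps\})$ and $r=r(x)=\min(\max(d,\eps),1/8)$. If $d<1/8$, let $x_0$ be a nearest point of $\{|u|\le\eps\}$, and let $U$ be the planar solution with parameter $p(x_0)$ that equals $u$ at $x_0$. Otherwise let $U=T_p^{-1}(p\cdot x)$. In either case $|u-U|\le C\eta r^{1+\alpha_1}$ in $B_r(x)$.

In $B_{r/2}(x)$, both $\beta_\eps(u)$ and $\beta_\eps(U)$ are at most $C/r$. This is clear if $r\le C\eps$. Otherwise $|u|>\eps$ in $B_r(x)$, and since $U$ has slope at least $m/2$, we get $|U|\ge mr/4-C\eta r>\eps$ in $B_{r/2}(x)$. The interior estimate thus bounds $u$ and $U$ in $C^{1,\bar\alpha}$ at scale $r$. Interpolation gives, with $\gamma=\bar\alpha/2$ and some $\vartheta=\vartheta(\bar\alpha)>0$,
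$$\|\nabla(u-U)\|_{L^\infty(B_{r/4}(x))}+r^\gamma[\nabla(u-U)]_{C^{0,\gamma}(B_{r/4}(x))}\le C(\eta r^{\alpha_1})^\vartheta .$$
This proves the lower bound in (b). Since $\nabla U$ has a constant direction $e$, the same estimate holds with $\nabla u/|\nabla u|-e$ in place of $\nabla(u-U)$.

Take $\alpha=\min(\gamma,\vartheta\alpha_1)$. The last estimate gives the H\"older bound for pairs with $|x-y|<\frac14\max(r(x),r(y))$. For the other pairs we may assume $|x-y|<1/100$. Their nearest layer points are then within $9|x-y|$ of each other, $\eps\le4|x-y|$, and \eqref{normals} completes the proof.
\end{proof}

\section{Two-point comparison and global profiles}\label{sec:global}

Assume \eqref{H} and fix $L$. Let $\GG$ be the set of locally uniform limits in $\R^n$ of sequences $(u_j)_{r_j}$, where $u_j$ is an $L$-Lipschitz solution of \eqref{eq} in $B_1$ with thickness $\eps_j$, and
$$|u_j(0)|\le\eps_j,\qquad r_j\to0,\qquad\eps_j/r_j\to0 .$$
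This set is compact and invariant under $u\mapsto u_r$. By Lemma~\ref{lem:limit} and \eqref{Slim}, each $u\in\GG$ solves $F^*(D^2u)=0$ in $\{u\ne0\}$. Moreover, if $a,b>0$ and $ad^+-bd^-$ touches $u$ at a zero of $u$, where $d\in C^2$ and $\nabla d\ne0$, then
\begin{equation}\label{fb}
(a^2-b^2)H(\nabla d)^2\le1\ \text{ for contact from below},\qquad
(a^2-b^2)H(\nabla d)^2\ge1\ \text{ from above}.
\end{equation}
In this section $V_p$ is formed with the limiting value $S(p)^2=1+H(p)^{-2}$.

\begin{theorem}[Classification of blow-ups]\label{thm:class}
If $u\in\GG$, then either $u\ge0$ or $u=V_p$ for some $p\ne0$.
\end{theorem}

Let $N(h)=\max\{q\cdot h:H(q)\le1\}$ be the norm dual to $H$. Call $z$ \emph{nonexpansive} if $z(x)-z(y)\le N(x-y)$ for all $x,y$. For $t>0$ put
$$Z_t(s)=\frac{s^+}{\sqrt{1+t^2}}-\frac{s^-}{t}.$$
For $s_1>s_2$, the difference $Z_t(s_1)-Z_t(s_2)$ decreases in $t$. By \eqref{fb}, a $C^2$ function $d$ with $\nabla d\ne0$ that touches $Z_t(u)$ at a zero of $u$ satisfies
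\begin{equation}\label{fbZ}
H(\nabla d)\le1\ \text{ for contact from below},\qquad H(\nabla d)\ge1\ \text{ from above}.
\end{equation}

\subsection{Propagation of a strict inequality}

\begin{proposition}\label{prop:twopoint}
Given $t_*>0$, there are $\delta\in(0,1/3)$ and $\bar\eta>0$, depending only on $t_*,L,F$, with the following property. Let $u\in\GG$, let $Z_{t_*}(u)$ be nonexpansive, and let $0<\eta\le\bar\eta$. Suppose that
$$Z_{t_*-6\eta}(u(x))-Z_{t_*-6\eta}(u(y))\le N(x-y)\qquad\text{whenever }|x|\le1,\ |x-y|=\delta .$$
Then $Z_{t_*-\eta}(u)$ is nonexpansive in $B_{\delta/2}$.
\end{proposition}

\begin{proof}
The constants $c,C$, and those implicit in $O(\cdot)$, depend only on $t_*,L,F$. We choose $k$ large, then $K\gg k^2$, and then $\bar\eta\le K^{-2}$ small.

\emph{Step 1: the two-point function.} Let $\zeta(s)=-\partial_tZ_t(s)|_{t=t_*}$. It is piecewise linear with positive slopes. Take $\delta=c/K$ so small that $K|\zeta(u(x))-\zeta(u(y))|\le1$ for $|x-y|\le\delta$. With $\chi(s)=1-e^{-k|s|}$, set
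\begin{gather*}
\Xi=3-6|x|^2+\chi(s_1)+\chi(s_2)+K\big(\zeta(s_1)-\zeta(s_2)\big),\\
\mathcal D(x,s_1,s_2)=Z_{t_*-\eta\Xi}(s_1)-Z_{t_*-\eta\Xi}(s_2).
\end{gather*}
We claim that
\begin{equation}\label{claim}
\mathcal D(x,u(x),u(y))\le N(x-y)\qquad\text{for }|x|\le1,\ |x-y|\le\delta .
\end{equation}
On this set $|\Xi|\le6$, $\Xi\le0$ when $|x|=1$, and $\Xi\ge1$ when $|x|\le1/3$. So \eqref{claim} holds on the boundary of the set, and it implies the proposition.

Suppose that \eqref{claim} fails. Replace $N$ by
$$N_j(h)=\max\{q\cdot h-|q|^2/(2j):H(q)\le1\}.$$
This function is $C^{1,1}$, it converges uniformly to $N$, and $\nabla N_j(h)$ is the projection of $jh$ onto the convex set $\{H\le1\}$. For large $j$, the function $\mathcal D(x,u(x),u(y))-N_j(x-y)$ has a positive interior maximum at a point $(x_0,y_0)$, with $u(x_0)>u(y_0)$ and $H(j(x_0-y_0))>1$. Fix such a $j$. Put $q=\nabla N_j(x_0-y_0)$, and let $e$ be the unit vector along $j(x_0-y_0)-q$. Then $H(q)=1$, $q\cdot e=N(e)\ge c$, and $N_j$ is affine near $x_0-y_0$ on the line through that point in direction $e$.

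Let $t_0$ be the value of $t_*-\eta\Xi$ at the maximum, and let
$$G=-\partial_t\big[Z_t(u(x_0))-Z_t(u(y_0))\big]_{t=t_0}.$$
Then $0<G\le C/K$.

\emph{Step 2: neither point is a zero of $u$.} Put $t_1=t_0-\eta GK$. Then
$$Z_{t_0}(s)+\eta GK\zeta(s)=Z_{t_1}(s)+O(\eta^2GK)|s|,$$
and $\eta^2GK\le\eta G$. Suppose $u(x_0)=0$. Fix $y=y_0$ and expand $\mathcal D$ on each side of $s_1=0$. For large $k$, maximality gives, near $x_0$,
$$Z_{t_1}(u)+\tfrac12\eta Gk|u|\le(q+12\eta Gx_0)\cdot(x-x_0)+C'|x-x_0|^2$$
with some finite $C'$. The left side is at least $(1+c\eta Gk)Z_{t_1}(u)$. Thus $Z_{t_1}(u)$ has an upper test $d$ with
$$0<H(\nabla d)\le\frac{1+C\eta G}{1+c\eta Gk}<1,$$
provided $k$ is large. This contradicts \eqref{fbZ}. If $u(y_0)=0$, the same expansion gives
$$(1-c\eta Gk)Z_{t_1}(u)\ge Z_{t_1}(u)-\tfrac12\eta Gk|u|\ge q\cdot(y-y_0)-C'|y-y_0|^2$$
near $y_0$. This is a lower test with $H(\nabla d)>1$, again contradicting \eqref{fbZ}. The constant $k$ is now fixed.

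\emph{Step 3: interior contact.} By Step 2, $u$ is $C^1$ near $x_0$ and $y_0$. Let $\ell_1,\ell_2$ be its tangent affine functions there. At the maximum, $\mu_1=\partial_{s_1}\mathcal D$ and $\mu_2=-\partial_{s_2}\mathcal D$ lie in $[c,C]$. The first-order conditions read $\mu_1\nabla u(x_0)=q+O(\eta)$ and $\mu_2\nabla u(y_0)=q$. Hence
\begin{equation}\label{de}
\partial_eu(x_0)\ge c,\qquad\partial_eu(y_0)\ge c .
\end{equation}
With $P(x,y)=\mathcal D(x,\ell_1(x),\ell_2(y))$, we have
$$\mathcal D(x,u(x),u(y))=P+\mu_1(u-\ell_1)(x)-\mu_2(u-\ell_2)(y)+o(|x-x_0|^2+|y-y_0|^2).$$
The functions $\mu_i(u-\ell_i)$ solve $F^*=0$, because $F^*$ is positively homogeneous.

For a direction $v=(\xi,\xi')$ with $|\xi|=|\xi'|=1$, put
$$\Gamma_v=\zeta'(u(x_0))\,\nabla u(x_0)\cdot\xi-\zeta'(u(y_0))\,\nabla u(y_0)\cdot\xi' .$$
Along $v$, the function $\Xi(x,\ell_1(x),\ell_2(y))$ has derivatives $\Xi_v=K\Gamma_v+O(k)$ and $\Xi_{vv}=O(k^2)$. Since $\eta K^2\le1$, the chain rule gives
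$$\partial_v^2P=\eta G\,\Xi_{vv}+2\eta\big(\Gamma_v+O(\eta)\big)\Xi_v+O(\eta^2\Xi_v^2)=\eta\big(2K\Gamma_v^2+O(k^2)\big).$$
Thus $\partial^2_{(\xi,\xi)}P\ge-C\eta k^2$, while \eqref{de} gives $\partial^2_{(e,-e)}P\ge\eta(cK-Ck^2)$. Since $N_j(x-y)$ is locally affine on the subspace $\Sigma$ of Lemma~\ref{lem:coupling}, that lemma yields $K\le Ck^2$. This is false for our choice of $K$.
\end{proof}

\subsection{Rigidity of extremal pairs}

\begin{lemma}\label{lem:rigid}
Let $u\in\GG$ and $t>0$. Suppose that $z=Z_t(u)$ is nonexpansive and $z(x_0)-z(y_0)=N(x_0-y_0)>0$. Then $u=V_p$ with $H(p)=t$.
\end{lemma}

\begin{proof}
Let $e=(x_0-y_0)/N(x_0-y_0)$. The function $z$ is affine on $[y_0,x_0]$, so $\partial_ez=1$ at some point of a component $D$ of $\{z\ne0\}$. For small $s>0$, the increments $z(\cdot+se)-z$ are in the Pucci class near that point and attain their maximum $s$ there. By the strong maximum principle, $\partial_ez\equiv1$ in $D$.

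Suppose $z>0$ in $D$. A line parallel to $e$ that meets $D$ meets it in a half-line, on which $z$ increases from $0$ to $\infty$. Since $z$ is Lipschitz, $D$ contains arbitrarily large balls centered on this half-line. So every line parallel to $e$ meets $D$. Extending $z|_D$ linearly along these lines gives a Lipschitz entire solution of $F^*=0$, which is affine by the interior estimate. Call it $\ell$. Then $D=\{\ell>0\}$, $H(\nabla\ell)=1$, and $z\ge\ell$ everywhere because $z$ is nonexpansive.

In $\{\ell<0\}$, the function $v=\min(z-\ell,|\ell|/2)\ge0$ is a supersolution of $\PP^-=0$, since $z<0$ wherever $z-\ell\le|\ell|/2$. If $v\not\equiv0$, Hopf's lemma gives $v\ge c|\ell|$ near a point of $\{\ell=0\}$. There
$$u\ge\sqrt{1+t^2}\,\ell^+-(1-c)t\,\ell^-,$$
which contradicts \eqref{fb}. Hence $z\equiv\ell$.

If $z<0$ in $D$, the same argument gives $D=\{\ell<0\}$ and $z\le\ell$. Unless $z\equiv\ell$, Hopf's lemma for $\min(\ell-z,\ell/2)$ gives $u\le(1-c)\sqrt{1+t^2}\,\ell^+-t\ell^-$ locally, again contradicting \eqref{fb}. Since $u(0)=0$, we conclude that $u=V_p$ with $p=t\nabla\ell$.
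\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Suppose $u^-\not\equiv0$. Since $u$ is Lipschitz and $u(0)=0$, there is a least $t_*\in(0,\infty)$ for which $Z_{t_*}(u)$ is nonexpansive. Take $R_k\to\infty$ with $u_{R_k}\to u_\infty\in\GG$. Then $Z_{t_*}(u_\infty)$ is nonexpansive.

Suppose that the inequality for $Z_{t_*}(u_\infty)$ is strict at every pair of distinct points. By compactness, the hypothesis of Proposition~\ref{prop:twopoint} then holds for $u_{R_k}$, with one $\eta>0$ and all large $k$. So $Z_{t_*-\eta}(u)$ is nonexpansive in $B_{\delta R_k/2}$ for all large $k$, contrary to the choice of $t_*$. Hence Lemma~\ref{lem:rigid} applies, and $u_\infty=V_p$ with $p\ne0$.

For large $k$, the diffuse solutions that approximate $u_{R_k}$ therefore satisfy the hypotheses of Theorem~\ref{thm:flat}. Passing to the limit in part (a), we get
$$|u(x)-V_{p_k}(x)|\le CR_k^{-\alpha}|x|^{1+\alpha}\qquad\text{in }B_{R_k/4},$$
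with $p_k$ in a compact subset of $\R^n\setminus\{0\}$. Now let $k\to\infty$.
\end{proof}

\section{Uniform regularity and completion of the proofs}\label{sec:completion}

The classification gives an alternative at each scale. Theorem~\ref{thm:flat} prevents the slope from drifting between scales.

\begin{proof}[Proof of Theorem~\ref{thm:layer}]
Write $u=u_\eps$. We use Theorem~\ref{thm:flat} on an annulus $\KK_{m'}$ that contains $\{m/4\le|p|\le L\}$, and we fix a small $\eta\le\eta_0$. By Theorem~\ref{thm:class}, \eqref{Slim}, and compactness, there are $r_1\in(0,1)$ and $C_1\ge1/\eta$ such that, whenever $C_1\eps\le r\le r_1$,
$$\text{either}\quad\sup_{B_1}u_r^-\le\eta,\qquad\text{or}\quad\|u_r-V_p\|_{L^\infty(B_1)}\le\eta\ \text{ for some }0<|p|\le L .$$
Let $r_0=r_1/2$, and let $y$ be as in the theorem, with $|y|\ge C_1\eps$. The function $s(r)=\sup_{B_1}u_r^-$ is continuous, and $s(|y|)\ge m$.

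Suppose that $s(r)=m/2$ for some $r\in[|y|,r_1]$. Then the second alternative holds, with $\big||p|-m/2\big|\le\eta$. By Theorem~\ref{thm:flat}(a), or directly if $|y|\ge r/4$,
$$u^-(y)\le(m/2+C\eta)|y|+C\eps\le(m/2+2C\eta)|y|<m|y|.$$
This is a contradiction. Hence $s(r_1)>m/2$, and $u_{r_1}$ satisfies the hypotheses of Theorem~\ref{thm:flat}. Part (b) gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The approximating solutions $u_j$ are locally uniformly Lipschitz by \cite{NST}. Every $x_0\in\partial\{u<0\}$ is a limit of points where $|u_j|\le\eps_j$. Otherwise, along a subsequence, $u_j<-\eps_j$ near $x_0$; then $u\le0$ solves $F=0$ there, contradicting the strong maximum principle.

Assume \eqref{nondeg}. By the preceding proof, the $u_j$ satisfy the rescaled hypotheses of Theorem~\ref{thm:flat} in a fixed neighborhood of $x_0$. By part (b), they increase uniformly in a fixed direction, and their zero sets converge to a $C^{1,\alpha}$ graph, which is $\{u=0\}$. By part (a), at each point $\bar x$ of this graph,
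$$|u(x)-V_{p(\bar x)}(x-\bar x)|\le C|x-\bar x|^{1+\alpha},\qquad|p(\bar x)|\ge c .$$
Interior estimates then give $C^{1,\alpha}$ regularity on each side, and \eqref{Slim} gives \eqref{law}.

It remains to show that, if \eqref{nondeg} fails, then $\nabla u(x)\to0$ as $x\to x_0$ within $\{u<0\}$. Suppose $|\nabla u(x_k)|\ge m>0$ along such a sequence, and let $y_k$ be a zero of $u$ nearest to $x_k$. The interior estimate and the Harnack inequality give $u(x_k)\le-cm|x_k-y_k|$. The argument above then applies in a ball about $y_k$ whose radius does not depend on $k$. For large $k$ this ball contains $x_0$, so \eqref{nondeg} holds. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
Each $u_R$ solves \eqref{eq} with the same $F$ and with $\eps=1/R$. So $u$ is Lipschitz by \cite{NST}. Suppose $u(y_k)\le-m|y_k|$ with $m>0$ and $|y_k|\to\infty$. If $u<-1$ everywhere, the Harnack inequality would make $u$ constant. After a translation and a decrease of $m$, we may thus assume $|u(0)|\le1$. Theorem~\ref{thm:layer}, applied to $u_{R_k}$ with $R_k=|y_k|/r_0$, gives $[\nabla u/|\nabla u|]_{C^{0,\alpha}(B_{|y_k|})}\le CR_k^{-\alpha}\to0$. Hence $\nabla u$ has constant direction.
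\end{proof}

\section{Failure of regularity for general operators}\label{sec:spiral}

We prove Theorem~\ref{thm:spiral}. The spiral and its barriers are constructed first, and the operator is then fitted to them.

\subsection{A cone with strict barriers}

For $w=(x,y)\in\R^3\times\R^3$, write $A=|x|^2$, $B=|y|^2$, and $\jw=1+|w|$. Let
$$\psi(A,B)=\frac{A-B}{\sqrt A},\qquad
L_\kappa(M)=\tr M_{xx}+(1-3\kappa)\lambda_2(M_{yy})+\kappa\tr M_{yy},$$
where $\lambda_2$ is the middle eigenvalue. The operator $L_\kappa$ is odd and homogeneous, and it is uniformly elliptic for $0<\kappa<1/3$. For a function $U(A,B)$,
$$L_\kappa(D^2U)=4AU_{AA}+6U_A+2U_B+4\kappa BU_{BB}.$$
Thus $L_\kappa(D^2\psi)=0$. On $\{A=B\}$ we have $|\nabla_x\psi|^2=|\nabla_y\psi|^2=4$. On $\{B\le A\}$,
\begin{equation}\label{psi}
\tfrac12A^{-1/2}\le\psi_A\le A^{-1/2}=-\psi_B,\qquad0\le-A\psi_{AA}\le\psi_A .
\end{equation}

Let $g_+(s)=(2/(1+s))^5$. Define $g_-$ on $[0,\infty)$ by $g_-(s-g_+(s))=g_+(s)$ for $s\ge1$. Both functions satisfy $g\asymp(1+s)^{-5}$, $-g'\asymp(1+s)^{-6}$, and $|g''|\le C(1+s)^{-7}$. Also $g_-'\ge-5/7$. The domains
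$$\Omega_\pm=\{A-B\pm g_\pm(B)\ge0\}$$
are smooth. The exchange of $x$ and $y$ maps $\Omega_-$ onto the closure of the complement of $\Omega_+$.

\begin{lemma}\label{lem:barrier}
There are $\kappa\in(0,1/3)$ and smooth functions $\psi_\pm(A,B)$ on $\Omega_\pm$, positive inside and zero on the boundary, such that:
\begin{enumerate}
\item[(i)] $\psi_-<\psi$ on $\Omega_-$, $\psi<\psi_+$ on $\{A\ge B\}$, and $|D^j(\psi_\pm-\psi)|\le C|w|^{-11-j}$ for $j\le2$ and large $|w|$;
\item[(ii)] $\partial_A\psi_\pm\ge c/\jw$ and $\partial_B\psi_\pm\le-c/\jw$;
\item[(iii)] $\mp L_\kappa(D^2\psi_\pm)\ge c\jw^{-13}$;
\item[(iv)] on $\partial\Omega_\pm$, both $|\nabla_x\psi_\pm|^2$ and $|\nabla_y\psi_\pm|^2$ equal $4+O(\jw^{-12})$, and
$$\mp\big(|\nabla_x\psi_\pm|^2+\kappa|\nabla_y\psi_\pm|^2-4-4\kappa\big)\ge c\jw^{-12}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta,\theta>0$ be small. On $\Omega_\pm$, define $D\ge0$ implicitly by
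$$D=A-B\pm h,\qquad h=g_\pm(\ell),\qquad\ell=B+\delta D .$$
For small $\delta$ the solution is unique and smooth, and it vanishes exactly on $\partial\Omega_\pm$. We have $\ell_A=\delta/(1\mp\delta g_\pm')$, $\ell_B=(1-\delta)/(1\mp\delta g'_\pm)$, and $\delta A\le C(1+\ell)$. Hence, with constants independent of $\delta$,
\begin{equation}\label{h}
h_A<0,\qquad|h_A|+A|h_{AA}|\le C\delta\frac h{1+\ell},\qquad h_B=(1+O(\delta))g_\pm'(\ell).
\end{equation}
Set
$$\psi_+=\psi(A+h,B),\qquad\psi_-=\psi\big(A-\theta h,\ B+(1-\theta)h\big).$$
In both cases $\psi_\pm=D/\sqrt P$, where $P$ is the first argument. Derivatives of $\psi$ below are evaluated at the shifted arguments, where \eqref{psi} applies.

For $\psi_+$ we have $P\ge\max(\ell,g_+(\ell))\ge(1+\ell)/2$. Use the identity $4P\psi_{AA}+6\psi_A+2\psi_B=0$ together with \eqref{psi} and \eqref{h}. This gives
$$L_0(D^2\psi_+)=-4h\psi_{AA}+2\psi_Ah_B+O(\delta)\frac{\psi_Ah}{1+\ell}\le\big(8-10+O(\delta)\big)\frac{\psi_Ah}{1+\ell}.$$
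For $\psi_-$ we have $P\ge\ell+h/2\ge c(1+\ell)$ and $A\le2P$. The same computation gives
$$L_0(D^2\psi_-)=P^{-1/2}\Big(-2g_-'(\ell)+O(\delta+\theta)\frac h{1+\ell}\Big).$$
Fix $\delta$ and $\theta$ small. Then $P\asymp1+\ell\asymp\jw^2$ and $h\asymp\jw^{-10}$, so (iii) holds for $\kappa=0$. Also $|D^jh|\le C\jw^{-10-j}$ for $j\le2$. With the monotonicity of $\psi$, this gives (i).

By \eqref{psi} and \eqref{h}, we have $\partial_A\psi_\pm\ge\psi_A/2$, $\partial_B\psi_+\le-P^{-1/2}$, and $\partial_B\psi_-\le-(1+h_B)P^{-1/2}$. Since $g_-'\ge-5/7$, (ii) follows.

On $\partial\Omega_\pm$ we have $|\nabla_x\psi_\pm|^2=4A(1\pm h_A)^2/P$. This is at most $4-4h/P$ for $\psi_+$, and at least $4+4\theta h/P$ for $\psi_-$. That is the inequality in (iv) for $\kappa=0$. The first assertion of (iv) follows from (i), since $B/A=1+O(|w|^{-12})$ on $\partial\Omega_\pm$ for large $|w|$. Finally, $B\,\partial_B^2\psi_\pm=O(\jw^{-13})$ because $\psi_{BB}=0$. So (iii) and (iv) persist for small $\kappa>0$.
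\end{proof}

Define three sign-changing functions by
$$W=\begin{cases}\psi(A,B),&A\ge B,\\-\psi(B,A),&A\le B,\end{cases}\quad
\overline W=\begin{cases}\psi_+(A,B)&\text{in }\Omega_+,\\-\psi_-(B,A)&\text{outside},\end{cases}\quad
\underline W=\begin{cases}\psi_-(A,B)&\text{in }\Omega_-,\\-\psi_+(B,A)&\text{outside}.\end{cases}$$
From now on we replace $y$ by $\sqrt\kappa\,y$ in these functions, so that $W$ has the sign of $Q$. We have $\underline W<W<\overline W$, and the differences are bounded. To a point $w$ we attach the weight $\mu=\jw^{-12}$ for the two barriers, and $\mu=0$ for $W$.

For $X\in\{W,\overline W,\underline W\}$ and $0<b<1$, put $X_b=X^+-bX^-$ and $J_b=4(1+\kappa)(1-b^2)$. The \emph{jump} of a function $v$ on its zero set is $|\nabla v^+|^2-|\nabla v^-|^2$. By (iv), for all small $b$,
\begin{equation}\label{jump}
\text{the jump equals }J_b\text{ for }W_b,\quad\text{is }\le J_b-c\mu\text{ for }\overline W_b,\quad\text{and is }\ge J_b+c\mu\text{ for }\underline W_b .
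\end{equation}

\subsection{Twisting the cone}

Let $\tau>0$ be small, and set
$$b=e^{-\pi/(2\tau)}.$$
Constants below are independent of $\tau$ and $b$. Write $w=x+iy$, $\omega=w/|w|$, $\nu=\nabla Q/|\nabla Q|$, and $m(w)=(1+\tau^2(\nu\cdot i\omega)^2)^{-1/2}$. Define
$$u(z)=J_b^{-1/2}\,(mW_b)\big(e^{i\tau\log|z|}z\big).$$
This function is Lipschitz and satisfies Theorem~\ref{thm:spiral}(a).

Fix $r_*\in(0,1)$ so small that $\overline W$ and $-\underline W$ exceed $2\sup_{B_{r_*}}|W|$ in $B_{r_*}$. Let $\rho(r)$ be smooth, positive, constant near $0$, and equal to $r$ for $r\ge r_*$. Define $\overline u$ and $\underline u$ by the formula for $u$, with three changes: use $\overline W_b$ or $\underline W_b$, replace $\log|z|$ by $\log\rho(|z|)$, and interpolate $m$ to $1$ near the origin by a fixed cutoff inside $B_{r_*}$. Then $\underline u<u<\overline u$, with bounded differences.

At a zero $w$ with unit normal $\mathbf n$, the twist and the factor $m$ multiply the jump by
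$$m^2\,|\mathbf n+\tau(\mathbf n\cdot i\omega)\omega|^2 .$$
For $W$ this equals $1$, since $\mathbf n=\nu\perp\omega$. For the barriers it is $1+O(\tau\mu)$, since $\mathbf n-\nu$ and $\mathbf n\cdot\omega$ are $O(\mu)$. By \eqref{jump}, for small $\tau$,
\begin{equation}\label{jump2}
\text{the jump of $\overline u$ is less than $1$, and the jump of $\underline u$ is greater than $1$.}
\end{equation}

We now describe the Hessians. Let $R_s$ be multiplication by $e^{is}$, and consider the group action
$$\MM_t(K)=e^{-t}R_{\tau t}^{T}KR_{\tau t}.$$
For $X\in\{W,\overline W,\underline W\}$ and $X(w)\ne0$, put $K^0=\rho(|w|)D^2X(w)$. When $X=W$ we take only $|w|=1$, which suffices by self-similarity. At the point $z$ corresponding to $w$, the twisted function has Hessian
$$J_b^{-1/2}\,s\,\MM_{\log\rho(|w|)}(K),\qquad K=K^0+\tau\rho(|w|)\,\mathcal E_\tau X(w).$$
Here $s=1$ in the positive phase and $s=b$ in the negative phase. By the chain rule, $\mathcal E_\tau$ is a linear differential operator of order two, and its coefficients of order $j$ are $O(\jw^{j-2})$. For $|w|\ge r_*$ they are homogeneous of degree $j-2$ and smooth uniformly in $\tau$, and $\mathcal E_\tau$ maps even functions to even functions.

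Put $\hat K=K$ in the positive phase and $\hat K=R_{\pi/2}KR_{\pi/2}^T$ in the negative phase. By the choice of $b$, in the negative phase $b\MM_t(K)=\MM_{t+\pi/(2\tau)}(\hat K)$. Thus every Hessian of $u$, $\overline u$, or $\underline u$ has the form $J_b^{-1/2}\MM_t(\hat K)$.

\begin{lemma}[Compatibility of the Hessians]\label{lem:hyp}
Let $\tau$ be small. Suppose that $(K,\mu)$ comes from $W$ or $\underline W$, and that $(K',\mu')$ comes from $W$ or $\overline W$. Then for every $t\in\R$ the matrix $Y=\hat K-\MM_t(\hat K')$ satisfies
$$\lambda_{\max}(Y)\ge c\,(|Y|+\mu+e^{-t}\mu').$$
\end{lemma}

\begin{proof}
We have $|K^0|\le C$ and $|K-K^0|\le C\tau$. The Hessian of a function $U(A,B)$ restricts to $2U_AI$ on the vectors of $\R^3\times\{0\}$ orthogonal to $x$, and similarly in $y$. By Lemma~\ref{lem:barrier}(ii), in either phase,
\begin{equation}\label{signs}
K^0\ge c\ \text{ on a plane in }\R^3\times\{0\},\qquad K^0\le-c\ \text{ on a plane in }\{0\}\times\R^3 .
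\end{equation}
In particular, $\hat K$ and $\hat K'$ have eigenvalues of both signs, of size at least $c$. This proves the lemma for $|t|\ge t_0$, where $t_0$ is independent of $\tau$. Assume from now on that $|t|\le t_0$.

\emph{Different phases.} The rotation $R_{\pi/2}$ exchanges the two factors $\R^3$. By \eqref{signs}, in one of the factors $\hat K$ is positive on a plane and $\hat K'$ is negative on a plane. Two planes in $\R^3$ share a line. Hence $\lambda_{\max}(Y)\ge c-C\tau$, which suffices.

\emph{The same phase.} We may drop the hats. Let $Y^0=K^0-e^{-t}(K')^0$. By Lemma~\ref{lem:barrier}(iii), each phase has a homogeneous uniformly elliptic operator $\mathcal L$ with $\mathcal L(K^0)\ge c\mu$ and $\mathcal L((K')^0)\le-c\mu'$. So $\PP^+(Y^0)\ge c(\mu+\mu')$ for the Pucci operator of $\mathcal L$. This implies
$$\lambda_{\max}(Y^0)\ge c\,(|Y^0|+\mu+\mu').$$
It is therefore enough to show that
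\begin{equation}\label{err}
|Y-Y^0|\le C\tau\,(|Y^0|+\mu+\mu').
\end{equation}
This is clear if $\mu+\mu'$ exceeds a fixed small constant. Otherwise, let $\Psi$ be the formula for $W$ in the given phase; it is $\pm\psi$ composed with a linear isomorphism. By Lemma~\ref{lem:barrier}(i),
$$K^0=D^2\Psi(\omega)+O(\mu),\qquad K-K^0=\tau\big(\mathcal E_\tau\Psi(\omega)+O(\mu)\big),$$
and likewise for $K'$. The points $\omega,\omega'$ lie in a compact set on which $\mathcal E_\tau\Psi$ is even and uniformly Lipschitz. Hence, with $d=|t|+\min_\pm|\omega\pm\omega'|$,
$$|Y-Y^0|\le C\tau(d+\mu+\mu'),\qquad|D^2\Psi(\omega)-D^2\Psi(e^t\omega')|\le|Y^0|+C(\mu+\mu').$$
In the original variables,
$$D^2_{yy}\psi=-\frac{2I}{|x|},\qquad
D^2_{xx}\psi=\frac1{|x|}\Big[\Big(1+\frac BA\Big)I-\Big(1+\frac{3B}A\Big)\frac{x\otimes x}A\Big],\qquad
D^2_{xy}\psi=\frac{2x\otimes y}{|x|^3}.$$
These blocks determine in turn $|x|$, $\pm x$, and $\pm(x,y)$, in a Lipschitz way on compact subsets of $\{x\ne0\}$. So $d\le C|D^2\Psi(\omega)-D^2\Psi(e^t\omega')|$, and \eqref{err} follows.
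\end{proof}

\subsection{The operator and the selection of the spiral}

Fix $\tau$. With $(K,\mu)$ and $(K',\mu')$ as in Lemma~\ref{lem:hyp}, $t\in\R$, and $c_1>0$ small, consider the sets
$$\mathcal A=\big\{J_b^{-1/2}\MM_t(\hat K-c_1\mu I)\big\}\cup\{0\},\qquad
\mathcal B=\big\{J_b^{-1/2}\MM_t(\hat K'+c_1\mu'I)\big\}\cup\{0\}.$$
The lemma gives $\lambda_{\max}(M-M')\ge c|M-M'|$ for $M\in\mathcal A$ and $M'\in\mathcal B$; the zero matrix is covered by letting $t\to\infty$. Hence $\PP^-_{1,\Lambda}(M'-M)\le0$ for some large $\Lambda$. Define
$$F_0(X)=\sup_{M\in\mathcal A}\PP^-_{1,\Lambda}(X-M),\qquad F=\max\big(\Lambda^{-1}F_0,\ \PP^-_{1,\Lambda}\big).$$
Then $F_0(0)=0$, and $F_0$ is $(1,\Lambda)$-elliptic. It is nonnegative on $\mathcal A$ and nonpositive on $\mathcal B$. Since $\PP^-_{1,\Lambda}\le F_0\le\PP^+_{1,\Lambda}$, the uniformly elliptic operator $F$ has the same sign as $F_0$ and equals the trace on nonnegative matrices. In particular, $S(p)^2=1+|p|^{-2}$ for every $\eps$.

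For $r>0$ put
$$\overline u^{\,r}(z)=r\,\overline u(e^{i\tau\log r}z/r),\qquad\underline u^{\,r}(z)=r\,\underline u(e^{i\tau\log r}z/r).$$
This transformation fixes $u$, preserves \eqref{jump2}, and acts on Hessians by $\MM_{\log r}$. Thus $\underline u^{\,r}<u<\overline u^{\,r}$, and off the respective zero sets
\begin{equation}\label{strict}
F(D^2\overline u^{\,r})<0<F(D^2\underline u^{\,r}).
\end{equation}
Uniformly on $\overline B_1$, both families tend to $u$ as $r\to0$. As $r\to\infty$, they tend to $+\infty$ and $-\infty$ respectively.

\begin{proof}[Proof of Theorem~\ref{thm:spiral}(b)]
Solutions exist by Schauder's theorem, since $\beta_\eps$ is bounded and continuous. Let $u^*$ and $u_*$ be the half-relaxed limits on $\overline B_1$ of any sequence of solutions with $\eps\to0$.

\emph{Boundary values.} Each $u_\eps$ lies below the solution of $F=0$ with the same data. So $u^*\le u$ on $\partial B_1$. For the lower bound, fix $z_0\in\partial B_1$ and $\delta>0$, and let
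$$d=u(z_0)-\delta+K\big(|z-2z_0|^{-\gamma}-1\big).$$
For a fixed large $\gamma$, we have $\PP^-(D^2d)>0$ and $|\nabla d|\ge cK$ in $B_1$. Define $\phi$ by $\phi(0)=0$ and $\phi'=(1+2C_1K^{-2}\int_{-\infty}^{\phi}\beta_\eps)^{1/2}$. If $C_1$ is large, all the functions $\phi(d-t)$ are strict subsolutions of \eqref{eq}. Since $1\le\phi'\le1+C_1K^{-2}$, for large $K$ independent of $\eps$ we have $\phi(d)\le u$ on $\partial B_1$ and $\phi(d(z_0))\ge u(z_0)-2\delta$. Sliding $t$ from $\infty$ to $0$ gives $u_\eps\ge\phi(d)$. Hence the $u_\eps$ are uniformly bounded, and $u_*\ge u$ on $\partial B_1$.

\emph{Sliding the barriers.} For large $r$ we have $u^*<\overline u^{\,r}$. Suppose a first contact occurs as $r$ decreases. It is interior, because $u^*\le u<\overline u^{\,r}$ on $\partial B_1$. By \eqref{strict} and Lemma~\ref{lem:limit}(a), it lies on the smooth hypersurface $\{\overline u^{\,r}=0\}$. Let $d$ now be the signed distance to this hypersurface. Both one-sided slopes of $\overline u^{\,r}$ are positive, and its jump is less than $1$. So there are $a_1,a_2>0$ with $a_1^2-a_2^2<1$ such that $a_1d^+-a_2d^-$ touches $u^*$ from above. This contradicts Lemma~\ref{lem:limit}(b).

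Hence $u^*<\overline u^{\,r}$ for all $r>0$, and $u^*\le u$. The family $\underline u^{\,r}$ gives $u_*\ge u$ in the same way. Therefore $u_\eps\to u$ uniformly on $\overline B_1$.
\end{proof}

\end{document}
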